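\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Kadec norms, $\sigma$-fragmentability and Asplund generation]{Counterexamples on Kadec renormings, $\sigma$-fragmentability and Asplund generated spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a descriptive Banach space with no equivalent Kadec norm, and a $\sigma$-fragmentable Banach space which is not descriptive. This answers in the negative questions going back to J.~E.~Jayne, I.~Namioka and C.~A.~Rogers. The first example also shows that Kadec renormability is not a three-space property. We further construct a $\sigma$-Asplund generated space which does not embed into any Asplund generated space; it comes from a quasi-Radon--Nikod\'ym compactum which is not a continuous image of a Radon--Nikod\'ym compactum. All three examples are $\C(K)$ spaces and exist in ZFC.
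\end{abstract}

\maketitle

\section{Introduction}

Several classes of nonseparable Banach spaces are recognized by a condition of the following form: for every $\varepsilon>0$, a certain set splits into countably many pieces, each of which behaves well up to $\varepsilon$. Subspaces of weakly compactly generated (WCG) spaces are characterized in this way in \cite{FGMZ}. C.~Correa, M.~C\'uth and J.~Somaglia \cite{CCS} used projectional skeletons which are shrinking up to $\varepsilon$ on such pieces to describe this class, as well as weakly $\mathcal K$-analytic and Va\v{s}\'ak spaces. Spaces with an equivalent locally uniformly rotund (LUR) norm have a characterization of the same form, in terms of small slices \cite{MOT}.

In these results, projections or slices are what turns approximate information into an exact convex object. This paper concerns the classical problems which ask whether the decompositions suffice without such help. Two of them come from the chain of inclusions
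\begin{multline*}
\text{projectional skeleton}\subset\text{LUR renormable}\subset\text{Kadec renormable}\\
\subset\text{descriptive}\subset\text{weakly \v{C}ech-analytic}\subset\sigma\text{-fragmentable}
\end{multline*}
(see Section~\ref{sec:prelim} for the last four classes). The first two inclusions are known to be strict. The others come from the work of G.~A.~Edgar \cite{E}, R.~W.~Hansell \cite{Han} and Jayne, Namioka and Rogers \cite{JNR1,JNR2}. Whether they can be reversed has been asked since the early 1990s, see also \cite{H,MOTV,O,R}. As far as we know, no two of the last four classes had been distinguished.

There was good evidence that these classes coincide. R.~Haydon \cite{H} proved that they do for spaces of continuous functions on trees. M.~Raja \cite{R} showed that every descriptive space carries a positively homogeneous function with the Kadec property, so that only convexity is missing; see also \cite{FOOR}. Our first result says that convexity cannot be recovered.

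\begin{thmx}\label{thm:A}
There is a separable scattered compact space $K$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\C(K)$ is descriptive.
\item The unit sphere of every equivalent norm on $\C(K)$ contains a sequence which converges weakly, but not in norm, to a point of that sphere. In particular, $\C(K)$ has no equivalent Kadec norm.
\item $\C(K)$ has a subspace $Y$ isometric to $c_0$ such that $\C(K)/Y$ has an equivalent Kadec norm.
\end{enumerate}
\end{thmx}

Thus Kadec renormability is not a three-space property; positive results under additional assumptions can be found in \cite{BKT}. Also, the weak and the norm Borel sets coincide in every descriptive space \cite{O,R}, so this coincidence does not imply Kadec renormability. W.~Marciszewski and R.~Pol \cite{MP} had shown the latter fact to be consistent with ZFC.

Our second result shows that the last inclusion of the chain is strict as well.

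\begin{thmx}\label{thm:B}
There is a scattered compact space $K$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\C(K)$ is $\sigma$-fragmentable.
\item $\C(K)$ is neither descriptive nor weakly \v{C}ech-analytic. In particular, it is not a weak$^*$ Borel subset of its bidual.
\item Some norm closed subset of $\C(K)$ is not weakly Borel.
\item Some subset of $\C(K)$ is scattered, but not $\sigma$-discrete, in the pointwise topology.
\end{enumerate}
\end{thmx}

Item (iv) answers the question in the title of \cite{AG}.

The third problem is the closest to the characterizations in \cite{CCS,FGMZ}. Among weakly Lindel\"of determined spaces, the subspaces of WCG spaces are exactly the $\sigma$-Asplund generated ones \cite{FMZ}. Every subspace of an Asplund generated space is $\sigma$-Asplund generated, and the problem is whether the converse holds, see \cite{Av,AK,FMZ}. In topological terms, is every quasi-Radon--Nikod\'ym compactum a continuous image of a Radon--Nikod\'ym compactum? This is true for zero-dimensional compacta \cite{Ar} and for those of weight less than $\mathfrak b$ \cite{Av}. A.~Avil\'es and P.~Koszmider \cite{AKo} found a quasi-Radon--Nikod\'ym compactum which is not Radon--Nikod\'ym, but theirs is a continuous image of one.

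\begin{thmx}\label{thm:C}
There is a quasi-Radon--Nikod\'ym compact space $K$ which is not a continuous image of any Radon--Nikod\'ym compact space. The space $\C(K)$ is $\sigma$-Asplund generated and is not isomorphic to a subspace of any Asplund generated space.
\end{thmx}

Several ingredients of the proofs are borrowed. In Theorem~\ref{thm:A}, the dyadic tree, the averaging over it and the stabilization on a cone come from Haydon's work on strictly convex norms \cite{H}. The new step is to attach a countable dense set, on which the averages can be kept away from their weak limit. Theorem~\ref{thm:B} uses a standard diagonalization at a singular strong limit cardinal. Its new feature is a rank which runs against the order of the construction. In Theorem~\ref{thm:C} we follow \cite{AKo} in replacing the points of a scattered space by metric compacta and anticipating all fragmenting metrics, and the scattered space is built by van Douwen's technique \cite{vD}. The new point is that small distortions can be added up over many levels while remaining small on each fibre.

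Section~\ref{sec:prelim} fixes the terminology. The three compact spaces are constructed in Section~\ref{sec:constr} and the theorems are proved in Section~\ref{sec:main}; each subsection there uses only the corresponding subsection of Section~\ref{sec:constr}. Section~\ref{sec:open} lists what remains open.

\section{Notation and Preliminaries}\label{sec:prelim}

Banach spaces are real and topological spaces are Hausdorff. We write $\chi_A$ for the characteristic function of $A$. The symbols $\subset^*$ and $=^*$ denote inclusion and equality modulo finite sets. A space is \emph{scattered} if each of its non-empty subsets has a relatively isolated point. It is \emph{$\sigma$-scattered} (\emph{$\sigma$-discrete}) if it is a countable union of scattered (relatively discrete) subsets.

If $K$ is a scattered compact space, then every $f\in\C(K)$ has countable range and $\C(K)^*=\ell_1(K)$. Hence the weak$^*$ topology of $\C(K)^{**}=\ell_\infty(K)$ is the pointwise topology on bounded sets. The set $\C(K,\Z)$ of integer-valued continuous functions always carries the pointwise topology.

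A topological space is \emph{$\varepsilon$-fragmented} by a pseudometric $d$ if each of its non-empty subsets has a non-empty relatively open subset of $d$-diameter at most $\varepsilon$. It is \emph{fragmented} by $d$ if this holds for all $\varepsilon>0$.

\begin{defin}
Let $X$ be a Banach space.
\begin{itemize}
\item A norm on $X$ is \emph{Kadec} if the weak and norm topologies agree on its unit sphere.
\item $X$ is \emph{descriptive} if for every $\varepsilon>0$ we can write $X=\bigcup_{n\in\omega}X_n$ so that each point of $X_n$ has a relative weak neighbourhood in $X_n$ of diameter at most $\varepsilon$.
\item $X$ is \emph{weakly \v{C}ech-analytic} if it is the result of the Souslin operation applied to Borel subsets of $(X^{**},w^*)$.
\item $X$ is \emph{$\sigma$-fragmentable} if for every $\varepsilon>0$ we can write $X=\bigcup_{n\in\omega}X_n$ so that each $(X_n,w)$ is $\varepsilon$-fragmented by the norm.
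\end{itemize}
\end{defin}

Descriptive spaces are also said to have the JNR property, or a countable cover by sets of small local diameter; see \cite{O} for the equivalence with Hansell's definition. Reductions like the next one are well known, cf.\ \cite{NP}.

\begin{lemma}\label{l:round}
Let $K$ be a scattered compact space. If $\C(K,\Z)$ is $\sigma$-scattered, then $\C(K)$ is $\sigma$-fragmentable. If $\C(K,\Z)$ is $\sigma$-discrete, then $\C(K)$ is descriptive.
\end{lemma}
\begin{proof}
Fix $\varepsilon>0$. For rational $q$ put $X_q:=\{f\in\C(K)\colon q\notin f[K]+\varepsilon\Z\}$. These sets cover $\C(K)$, because $f[K]+\varepsilon\Z$ is closed and countable. The map $R_q\colon X_q\to\C(K,\Z)$, $R_qf:=\lfloor (f-q)/\varepsilon\rfloor$, is continuous for the pointwise topologies, and its fibres have diameter at most $\varepsilon$.

Let $\C(K,\Z)=\bigcup_n P_n$ with each $P_n$ scattered, respectively discrete. If $H\subset R_q^{-1}[P_n]$ and $g$ is isolated in $R_q[H]$, then $H\cap R_q^{-1}(g)$ is relatively weakly open in $H$. So the sets $R_q^{-1}[P_n]$ form the required cover in both cases.
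\end{proof}

For a bounded set $\A\subset X$ put $\rho_\A(x^*,y^*):=\sup_{x\in\A}|x^*(x)-y^*(x)|$. We regard a compact space $K$ as a subset of $\C(K)^*$.

\begin{defin}
Let $X$ be a Banach space and $K$ a compact space.
\begin{itemize}
\item $X$ is \emph{Asplund generated} if some operator from an Asplund space into $X$ has dense range.
\item A bounded set $\A\subset X$ is \emph{$\varepsilon$-Asplund} if, for every countable $\A_0\subset\A$, the ball $B_{X^*}$ has a countable $\varepsilon$-dense subset with respect to $\rho_{\A_0}$. The space $X$ is \emph{$\sigma$-Asplund generated} if, for every $\varepsilon>0$, $B_X$ is a countable union of $\varepsilon$-Asplund sets.
\item $K$ is \emph{Radon--Nikod\'ym} if it is fragmented by a metric which is lower semicontinuous on $K\times K$.
\item $K$ is \emph{quasi-Radon--Nikod\'ym} if, for every $\varepsilon>0$, $\C(K)$ is a countable union of bounded sets $\A$ such that $K$ is $\varepsilon$-fragmented by $\rho_\A$.
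\end{itemize}
\end{defin}

The last condition was introduced in \cite{FHM} under the name of countable lower fragmentability. By \cite{Av} it is equivalent to the definition given in \cite{Ar}. We shall use the fact that weak$^*$ compact subsets of the dual of an Asplund generated space are Radon--Nikod\'ym, see \cite{N} or \cite[Section~1.5]{F}.

Finally, we recall a standard way of building scattered spaces. Let $S$ be locally compact and let $(W_n)$ be a locally finite sequence of pairwise disjoint, possibly empty, compact open subsets of $S$. To \emph{attach} a point $t\notin S$ to $(W_n)$ means to topologize $S\cup\{t\}$ so that $S$ is an open subspace and the sets $\{t\}\cup\bigcup_{n\ge k}W_n$ form a base at $t$. The new space is Hausdorff by local finiteness, and
\[A_t:=\{t\}\cup\bigcup_nW_n\]
is compact and open in it. Suppose that we start from the empty space and attach points by transfinite recursion, taking unions at limit stages. Then every stage is open in the final space. That space is scattered, has a base of compact open sets, and all its compact subsets are countable.

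\section{Construction of the compact spaces}\label{sec:constr}

\subsection{A compactification of $\omega$ by the dyadic tree}

Let $T=2^{<\omega_1}$ be the tree of all countable transfinite sequences of zeros and ones, ordered by extension. We write $t\sigma$ for concatenation, $s\wedge t$ for the longest common initial segment, and $[0,t]:=\{s\in T\colon s\le t\}$. We regard $T$ and $\omega$ as disjoint.

\begin{lemma}\label{l:sets}
There are infinite sets $D_t\subset\omega$, $t\in T$, such that $D_s\cap D_t=^*D_{s\wedge t}$ for all $s,t\in T$, and $D_t\setminus D_s$ is infinite whenever $s<t$.
\end{lemma}
\begin{proof}
We construct $D_t\subset E_t\subset\omega$ with $E_t\setminus D_t$ infinite, such that $D_s\subset^*D_t$ and $E_t\subset^*E_s$ for $s<t$. Let $D_\emptyset$ be the set of even numbers and $E_\emptyset:=\omega$. Given $D_t$ and $E_t$, split $E_t\setminus D_t$ into four infinite sets $P_0,P_1,Q_0,Q_1$ and put $D_{ti}:=D_t\cup P_i$ and $E_{ti}:=D_{ti}\cup Q_i$ for $i=0,1$.

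If $t$ has limit length, take $s_0<s_1<\dots$ with supremum $t$ and put
\[D:=\bigcup_n\,(D_{s_n}\cap E_{s_0}\cap\dots\cap E_{s_n}).\]
Then $D_{s_n}\subset^*D\subset^*E_{s_n}$ for all $n$. Choose an infinite $Q$ with $Q\subset^*E_{s_n}\setminus D_{s_n}$ for all $n$, and put $D_t:=D\setminus Q$ and $E_t:=D\cup Q$.

If $s,t$ are incomparable and $w=s\wedge t$, then $D_w\subset^*D_s\cap D_t\subset^*E_{w0}\cap E_{w1}=D_w$. The remaining assertions are immediate.
\end{proof}

Put $L_t:=[0,t]\cup D_t$, so that $L_s\cap L_t=^*L_{s\wedge t}$. Let $K_1:=\omega\cup T\cup\{\infty\}$ carry the weakest topology in which all the sets $L_t$, $t\in T$, and $\{n\}$, $n\in\omega$, are clopen.

\begin{prop}\label{p:K1}
The space $K_1$ is compact and scattered, and $\omega$ is dense in it. Every $f\in\C(K_1,\Z)$ has the form
\begin{equation}\label{eq:rep1}
f=f(\infty)+w+\sum_{t\in T}a_t(f)\chi_{L_t},
\end{equation}
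where $w$ is an integer-valued function supported by a finite subset of $\omega$, the sum is finite, and $a_t(f)=f(t)-f(t0)-f(t1)+f(\infty)$.
\end{prop}
\begin{proof}
The given clopen sets separate points. Let $\mathcal U$ be a free ultrafilter on $K_1$. If it contains no $L_t$, it converges to $\infty$. Otherwise take $t$ of minimal length with $L_t\in\mathcal U$. Since $L_s\cap L_t=^*L_{s\wedge t}$, we have $L_s\in\mathcal U$ if and only if $s\ge t$, that is, if and only if $t\in L_s$. So $\mathcal U$ converges to $t$, and $K_1$ is compact.

The points of $\omega$ are isolated. If a set misses $\omega$ and meets $T$, then any of its minimal nodes $t$ is isolated in it by $L_t$. Hence $K_1$ is scattered. Every neighbourhood of $t\in T$ almost contains $D_t$ or some $D_t\setminus D_s$ with $s<t$, and every neighbourhood of $\infty$ meets $T$. Hence $\omega$ is dense.

The integer combinations of the functions $1$, $\chi_{\{n\}}$ and $\chi_{L_t}$ form a ring. By compactness this ring contains the characteristic function of every clopen set, so it equals $\C(K_1,\Z)$. The functional $a_t$ vanishes at $1$ and at each $\chi_{\{n\}}$, while $a_t(\chi_{L_s})$ is $1$ for $s=t$ and $0$ otherwise. This gives \eqref{eq:rep1}.
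\end{proof}

\subsection{A scattered space with a reversed rank}

Put $\mu:=\beth_\omega$ and $\lambda:=2^\mu$. Since $\mu$ is a strong limit cardinal of countable cofinality,
\[\mu^{\aleph_0}=\lambda=\lambda^\mu\qquad\text{and}\qquad\operatorname{cf}\lambda>\mu>\cc.\]
A \emph{scheme} is a pair $(\alpha,(B_\sigma)_{\sigma\in\mu^{<\omega}})$, where $\alpha<\omega_1$ and the $B_\sigma$ are pairwise disjoint countable, possibly empty, subsets of $\lambda$. There are $\lambda$ schemes. We list them in a sequence of length $\lambda$ in which each occurs cofinally often.

We define a topology on the set $\lambda$ and a function $\rk\colon\lambda\to\omega_1$ by attaching the ordinals $y<\lambda$ one by one. Let $(\alpha,(B_\sigma))$ be the $y$-th scheme, and put $\rk(y):=\alpha$.

Suppose first that every $B_\sigma$ is a compact open subset of $\{z\colon z<y\}$ on which $\rk>\alpha$. For $z<y$ the set $\Sigma_z:=\{\sigma\colon B_\sigma\cap A_z\ne\emptyset\}$ is countable. So at most $\cc$ branches $\eta\in\mu^\omega$ have infinitely many initial segments in $\Sigma_z$. As $|y|\cdot\cc<\mu^{\aleph_0}$, there is $\eta\in\mu^\omega$ such that each $A_z$, $z<y$, meets only finitely many of the sets $B_{\eta|n}$. We attach $y$ to $(B_{\eta|n})_{n\in\omega}$.

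In all other cases we attach $y$ as an isolated point, with $A_y=\{y\}$. Let $K_2:=\lambda\cup\{\infty\}$ be the one-point compactification of the resulting space.

\begin{prop}\label{p:K2}
The compact space $K_2$ is scattered and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $z\in A_y\setminus\{y\}$, then $z<y$ and $\rk(z)>\rk(y)$.
\item Let $\alpha<\omega_1$ and let $B_\sigma$, $\sigma\in\mu^{<\omega}$, be pairwise disjoint compact open subsets of $\lambda$ on which $\rk>\alpha$. Then for cofinally many $y<\lambda$ we have $\rk(y)=\alpha$ and $A_y=\{y\}\cup\bigcup_nB_{\eta|n}$ for some $\eta\in\mu^\omega$.
\item Every $f\in\C(K_2,\Z)$ can be written uniquely as a finite sum $f=f(\infty)+\sum_ya_y(f)\chi_{A_y}$ with integer coefficients.
\end{enumerate}
\end{prop}
\begin{proof}
Only (c) is not immediate from the construction and from $\operatorname{cf}\lambda>\mu$. We may assume that $f(\infty)=0$ and $f\neq0$. The support of $f$ is a compact subset of $\lambda$. Since initial segments of $\lambda$ are open, it has a largest element $y$. The function $f-f(y)\chi_{A_y}$ is supported below $y$, so existence follows by induction on $y$. For uniqueness, evaluate a non-trivial combination at its largest index.
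\end{proof}

\subsection{A bundle with equicontinuous transition maps}

Put $\Delta:=\{0,1\}^\omega$ and $Z:=[0,1]\times\Delta$, and fix a compatible metric $\varrho$ on $Z$. A \emph{request} is a sequence $(D_n,h_n)_{n\ge1}$ such that each $D_n\subset\R$ is countable, each $h_n\colon Z\to Z$ is continuous, and the intersection $\bigcap_n\overline{D_n}$ of the Euclidean closures is uncountable. There are $\cc$ requests. We list them in a sequence of length $\cc$ in which each occurs $\cc$ times.

By attaching points we build a space $S\subset\R$ whose topology is finer than the Euclidean one. Together with $t\in S$ we define a map $p_t\colon A_t\times Z\to Z$ with $p_t(t,z)=z$, in such a way that the family
\[G_t:=\{p_t(s,\cdot)\colon s\in A_t\}\]
of self-maps of $Z$ is equicontinuous.

At stage $\xi<\cc$, let $(D_n,h_n)$ be the $\xi$-th request. The set $\bigcap_n\overline{D_n}$ has cardinality $\cc$, so we can pick in it a point $t$ not used before. If all points of $\bigcup_nD_n$ have already been attached, choose $s_n\in D_n$ with $|s_n-t|$ strictly decreasing and less than $1/n$. If, in addition, the family
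\begin{equation}\label{eq:family}
\{h_n\circ g\colon n\ge1,\ g\in G_{s_n}\}
\end{equation}
is equicontinuous, we say that $t$ \emph{fulfils} the request \emph{along} $(s_n)$. In that case choose pairwise disjoint compact open sets $W_n$ with
\[s_n\in W_n\subset A_{s_n}\cap(t-\tfrac1n,t+\tfrac1n).\]
They form a locally finite sequence in the space built so far. Attach $t$ to $(W_n)$ and put $p_t:=h_n\circ p_{s_n}$ on $W_n\times Z$. Then $G_t\setminus\{\Id\}$ is contained in the family \eqref{eq:family}. In all other cases attach $t$ as an isolated point, so that $G_t=\{\Id\}$.

We give the set $S\times Z$ the topology generated by the sets $V\times Z$ and $p_t^{-1}[O]$, where $V\subset S$ and $O\subset Z$ are open and $t\in S$.

\begin{prop}\label{p:K3}
The space $S\times Z$ is locally compact. Its one-point compactification $K_3$ has the following properties.
\begin{enumerate}[label=(\alph*)]
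\item A net $(s_i,z_i)$ converges to $(s,z)$ if and only if $s_i\to s$ in $S$ and $p_s(s_i,z_i)\to z$. In particular, each fibre $\{s\}\times Z$ carries the topology of $Z$.
\item For every $f\in\C(K_3)$ the family $\{f(s,\cdot)\colon s\in S\}$ is equicontinuous.
\item Every non-empty open interval contains uncountably many $t\in S$ with $G_t=\{\Id\}$.
\item Suppose that a request satisfies $\bigcup_nD_n\subset S$, and that \eqref{eq:family} is equicontinuous for every choice of $s_n\in D_n$. Then uncountably many points fulfil it.
\end{enumerate}
\end{prop}
\begin{proof}
If $s\in A_t$, then there are a neighbourhood $V\subset A_s\cap A_t$ of $s$ and a continuous $g\colon Z\to Z$ with $p_t=g\circ p_s$ on $V\times Z$. This follows by induction on the stage of $t$: it is trivial for $s=t$, and for $s\in W_n$ we apply the induction hypothesis to $s_n$ and compose with $h_n$. Consequently the sets $(V\times Z)\cap p_s^{-1}[O]$, with $V\ni s$ and $O\ni z$ open, form a base at $(s,z)$. This proves (a) and shows that the topology is Hausdorff.

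Given an ultrafilter on $A_t\times Z$, its projection converges to some $s\in A_t$, and its image under $p_s$ converges to some $z\in Z$. By (a), the open set $A_t\times Z$ is therefore compact.

The functions satisfying (b) form a closed unital subalgebra of $\C(K_3)$. For $t\in S$ and $F\in\C(Z)$ this subalgebra contains $F\circ p_t$, extended by zero. These functions separate points, so (b) follows from the Stone--Weierstrass theorem.

For (c), take a request in which all $D_n$ equal one countable dense subset of a closed subinterval and $(h_n)$ is not equicontinuous. It occurs $\cc$ times and is never fulfilled, since $\Id\in G_s$ for all $s$. Finally, (d) holds because $\operatorname{cf}\cc>\omega$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Descriptive spaces and Kadec norms}

We use the following stabilization property of $T=2^{<\omega_1}$.

\begin{lemma}\label{l:stab}
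Let $\Phi$ be any map from $T$ into a separable metric space. There is $t\in T$ with the following property: if an open set $U$ contains $\Phi(u)$ for some $u\ge t$, then for every $s\ge t$ there is $v\ge s$ with $\Phi(v)\in U$.
\end{lemma}
\begin{proof}
Say that $t$ \emph{decides} $U$ if either no $v\ge t$ has $\Phi(v)\in U$, or every $s\ge t$ has an extension $v$ with $\Phi(v)\in U$. Every node has an extension which decides $U$, and all further extensions decide $U$ too. Increasing sequences in $T$ have upper bounds, so some $t$ decides all members of a countable base. This $t$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $K:=K_1$.

(i) Split $\C(K,\Z)$ into countably many pieces according to the value $f(\infty)$, the function $w$, and the number of non-zero coefficients in \eqref{eq:rep1}. Let $f,g$ belong to the same piece and suppose that they agree at $t$, $t0$ and $t1$ for each of the finitely many $t$ with $a_t(f)\ne0$. Then $a_t(g)=a_t(f)$ for these $t$, and $g$ has no other non-zero coefficients. So $g=f$. Hence the pieces are discrete and Lemma~\ref{l:round} applies.

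(ii) Let $\|\cdot\|$ be an equivalent norm on $\C(K)$. Nodes of successor length are isolated in $K\setminus\omega$. Hence for each $t\in T$ the function
\[y_t:=\chi_{[0,t]}+\sum_{k\ge1}2^{-k}\sum_{\sigma\in2^k}\chi_{\{t\sigma\}}\]
is continuous on $K\setminus\omega$. Extend it to a continuous function $f_t\colon K\to[0,1]$. Fix the node $t$ which Lemma~\ref{l:stab} gives for the map
\[\Phi(u):=(f_u|_\omega,\|f_u\|)\in[0,1]^\omega\times\R.\]

Let $n\ge1$. The open set
\[U_n:=\{(a,r)\colon |a(k)-f_t(k)|<\tfrac1n\text{ for }k\le n,\ r<\|f_t\|+\tfrac1n\}\]
contains $\Phi(t)$. So there is $u\ge t0$ with $\Phi(u)\in U_n$. We have $f_u(t0)-f_t(t0)=\frac12$, and $\omega$ is dense in $K$. Hence $f_u(d_n)>f_t(d_n)+\frac13$ for some $d_n\in\omega$. Thus $\Phi(u)$ belongs to the open set
\[V_n:=\{(a,r)\in U_n\colon a(d_n)>f_t(d_n)+\tfrac13\}.\]
Using the choice of $t$ again, pick for every $\sigma\in2^n$ a node $v_\sigma\ge t\sigma$ with $\Phi(v_\sigma)\in V_n$, and put
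\[g_n:=2^{-n}\sum_{\sigma\in2^n}f_{v_\sigma}.\]
By convexity,
\begin{equation}\label{eq:gn}
\|g_n\|<\|f_t\|+\tfrac1n,\qquad \max_{k\le n}|g_n(k)-f_t(k)|<\tfrac1n,\qquad g_n(d_n)>f_t(d_n)+\tfrac13.
\end{equation}

The function $y_{v_\sigma}$ equals $1$ on $[0,t\sigma]$ and vanishes outside $[0,t\sigma]\cup\{s\colon s\ge t\sigma\}$. The cones $\{s\colon s\ge t\sigma\}$, $\sigma\in2^n$, are pairwise disjoint. It follows that $g_n=f_t$ on $\bigcup_{\sigma\in2^n}[0,t\sigma]$, and that both functions take values in $[0,2^{-n}]$ on the rest of $K\setminus\omega$.

Together with \eqref{eq:gn}, this shows that the bounded sequence $(g_n)$ converges to $f_t$ pointwise on $K$, hence weakly. By \eqref{eq:gn} and weak lower semicontinuity of the norm, $\|g_n\|\to\|f_t\|\neq0$. But $\|g_n-f_t\|_\infty>\frac13$ for all $n$. So $(g_n/\|g_n\|)$ is the required sequence.

(iii) The kernel of the restriction map from $\C(K)$ onto $\C(K\setminus\omega)$ is isometric to $c_0$. The space $K\setminus\omega$ is the one-point compactification of $T$ with its interval topology, so $\C(K\setminus\omega)$ is isomorphic to $\C_0(T)\oplus\R$. Haydon \cite{H} proved that $\C_0(T)$ has an equivalent Kadec norm when $T$ is the full dyadic tree of height $\omega_1$, and (iii) follows.
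\end{proof}

\subsection{$\sigma$-fragmentable spaces}

We identify each subset of $\lambda$ with its characteristic function on $K_2$. Then $Q:=\{0,1\}^\lambda$ is a weak$^*$ compact subset of $\C(K_2)^{**}$, and $Q\cap\C(K_2)$ consists of the compact open subsets of $\lambda$. The key fact is that countably many open subsets of $Q$ can detect neither continuity nor the rank.

\begin{lemma}\label{l:generic}
Let $\OO$ be a countable family of open subsets of $Q$. There are $\OO'\subset\OO$ and $\alpha_0<\omega_1$ such that for every $\alpha\in[\alpha_0,\omega_1)$ there is a non-isolated point $y<\lambda$ with $\rk(y)=\alpha$ and
\[\{O\in\OO\colon A_y\in O\}=\{O\in\OO\colon A_y\setminus\{y\}\in O\}=\OO'.\]
\end{lemma}
\begin{proof}
Call an open set $O\subset Q$ \emph{persistent} if, for every $\alpha<\omega_1$ and every $M\subset\lambda$ with $|M|\le\mu$, it contains a compact open set $B\subset\lambda\setminus M$ on which $\rk>\alpha$. By Proposition~\ref{p:K2}(b), applied with all $B_\sigma$ empty, there are cofinally many isolated points of each rank. So $O^*:=Q\setminus\{\emptyset\}$ is persistent. Let $\OO'$ consist of the persistent members of $\OO$.

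For each $O\in\OO\setminus\OO'$ fix a pair $(\alpha_O,M_O)$ witnessing that $O$ is not persistent. Take $\alpha_0<\omega_1$ larger than all $\alpha_O$ and put $M:=\bigcup_OM_O$. An open subset of $\lambda$ agrees on any given finite set with one of its compact open subsets. Therefore
\begin{equation}\label{eq:nonpers}
\begin{gathered}
\text{if $V\subset\lambda\setminus M$ is open and $\rk\ge\alpha_0$ on $V$,}\\
\text{then $V$ belongs to no member of $\OO\setminus\OO'$.}
\end{gathered}
\end{equation}

Now fix $\alpha\in[\alpha_0,\omega_1)$. Let $(O_n)_{n\in\omega}$ list $\OO'\cup\{O^*\}$, with $O^*$ repeated infinitely often. For each $n$, persistence allows us to choose recursively pairwise disjoint compact open sets $B^n_\xi\in O_n$, $\xi<\mu^+$, which miss $M$ and on which $\rk>\alpha$. Choose finite sets $F^n_\xi\subset\lambda$ such that every set agreeing with $B^n_\xi$ on $F^n_\xi$ belongs to $O_n$. By the $\Delta$-system lemma we may assume that $(F^n_\xi)_{\xi<\mu^+}$ is a $\Delta$-system with root $R_n$.

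For fixed $n$, each point of $\lambda$ lies in $B^n_\xi\cup(F^n_\xi\setminus R_n)$ for at most two indices $\xi$. So, by a recursion of length $\mu$, we can select for every $\sigma\in\mu^{<\omega}$ a pair $(B_\sigma,F_\sigma)$ among the pairs $(B^{|\sigma|}_\xi,F^{|\sigma|}_\xi)$ such that the sets $B_\sigma\cup(F_\sigma\setminus R_{|\sigma|})$ are pairwise disjoint and miss $\bigcup_nR_n$. In particular,
\[B_\tau\cap F_\sigma=\emptyset\qquad\text{whenever }\tau\ne\sigma.\]

By Proposition~\ref{p:K2}(b) there are $\eta\in\mu^\omega$ and $y<\lambda$, larger than all elements of $M\cup\bigcup_\sigma(B_\sigma\cup F_\sigma)$, such that $\rk(y)=\alpha$ and $A_y=\{y\}\cup\bigcup_nB_{\eta|n}$. For each $n$, both $A_y$ and $A_y\setminus\{y\}$ agree with $B_{\eta|n}$ on $F_{\eta|n}$, and so both belong to $O_n$. By \eqref{eq:nonpers}, neither belongs to a member of $\OO\setminus\OO'$. Finally, $B_{\eta|n}\ne\emptyset$ whenever $O_n=O^*$, so $y$ is not isolated.
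\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $K:=K_2$.

(i) Well-order $\lambda$ by putting $y\prec z$ if $(\rk(y),y)$ precedes $(\rk(z),z)$ lexicographically. By Proposition~\ref{p:K2}(a),
\begin{equation}\label{eq:tri}
z\in A_y\ \Longrightarrow\ y\preceq z.
\end{equation}
For $c\in\Z$ and $m\in\omega$, let $P_{c,m}$ be the set of those $f\in\C(K,\Z)$ with $f(\infty)=c$ which have exactly $m$ non-zero coefficients $a_y(f)$. By Lemma~\ref{l:round} it suffices to show that $P_{c,m}$ is scattered.

To each $f\in P_{c,m}$ assign the tuple $y_1\prec\dots\prec y_m$ of indices of its non-zero coefficients. Given a non-empty $H\subset P_{c,m}$, choose $f\in H$ whose tuple $(y_1,\dots,y_m)$ is lexicographically least. Suppose that some $g\in H\setminus\{f\}$ agrees with $f$ at the points $y_1,\dots,y_m$. Let $z$ be $\prec$-least with $a_z(f)\ne a_z(g)$. By \eqref{eq:tri},
\[f(z)-g(z)=a_z(f)-a_z(g)\ne0.\]
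So $z$ is none of the $y_i$, which means that $a_z(f)=0\ne a_z(g)$. The tuples of $f$ and $g$ have the same length and the same entries below $z$. The next entry is $z$ for $g$ and is larger than $z$ for $f$. This contradicts the choice of $f$. Hence $f$ is isolated in $H$.

(ii) and (iv). Call $E\subset Q$ \emph{determined} if there is a countable family $\OO$ of open subsets of $Q$ such that any two points lying in the same members of $\OO$ are both in $E$ or both outside $E$. Determined sets form a $\sigma$-algebra which contains the open sets and is closed under the Souslin operation.

For $y$ as in Lemma~\ref{l:generic}, the function $\chi_{A_y}$ is continuous and $\chi_{A_y\setminus\{y\}}$ is not. So $Q\cap\C(K)$ is not determined, and $\C(K)$ is not weakly \v{C}ech-analytic.

A relatively discrete subset of $Q$ is open in its closure, hence Borel. Thus $Q\cap\C(K)$ is not $\sigma$-discrete. Distinct points of this set are at distance $1$, so $\C(K)$ is not descriptive. It also follows that one of the scattered sets $P_{c,m}$ is not $\sigma$-discrete.

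(iii) The set $E:=\{\chi_{A_y}\colon\rk(y)\text{ is even}\}$ is norm closed. If it were weakly Borel, it would be the trace on $\C(K)$ of a Borel subset of $Q$, determined by some countable family $\OO$. Apply Lemma~\ref{l:generic} to $\OO$ with $\alpha=\alpha_0$ and $\alpha=\alpha_0+1$. We obtain two continuous functions lying in the same members of $\OO$. Since $y=\max A_y$ for every $y$, exactly one of them belongs to $E$, a contradiction.
\end{proof}

\subsection{$\sigma$-Asplund generated spaces}

We write points of $S\times Z\subset K_3$ as triples $(t,\theta,u)$, with $\theta\in[0,1]$ and $u\in\Delta$. For $m\ge1$ and $i\in\omega$, let $\G_{m,i}$ consist of the identity of $Z$ and all maps
\[(\theta,u)\longmapsto\Big(\min\Big\{1,\ \theta+c+\frac{u(j)}m\Big\},\ w\Big),\qquad c\ge0,\ j\le i,\ w\in\Delta.\]
Each $\G_{m,i}$ is equicontinuous and closed under composition, and $\G_{m,i}\subset\G_{m,i+1}$. Moreover,
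\begin{equation}\label{eq:equi}
\bigcup_{m\ge1}\G_{m,i_m}\text{ is equicontinuous for every sequence }(i_m).
\end{equation}
Indeed, the term $u(j)/m$ is uniformly small for large $m$, and the remaining values of $m$ involve only finitely many coordinates $j$.

Suppose that $L$ is a compact space fragmented by a lower semicontinuous metric $d$, and that $\pi\colon L\to K_3$ is a continuous surjection. For $a,b\in K_3$ put
\[e(a,b):=\min\{d(x,y)\colon\pi(x)=a,\ \pi(y)=b\}.\]
The minimum is attained by compactness, so $e(a,b)>0$ for $a\ne b$. Each set $\{e\le\delta\}$ is closed, being the image of the compact set $\{d\le\delta\}$. The next lemma will show that this situation is impossible.

\begin{lemma}\label{l:growth}
Let $m\ge1$, $k\in\{0,\dots,m\}$ and $\delta>0$. Every non-empty open interval $J$ contains uncountably many $t\in S$ such that $G_t\subset\G_{m,i}$ for some $i$, and
\[e\big((t,0,u),(t,\tfrac km,u)\big)\le\delta\qquad\text{for all }u\in\Delta.\]
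\end{lemma}
\begin{proof}
Fix $m$. We argue by induction on $k$, for all $\delta$ and $J$ at once. The case $k=0$ is Proposition~\ref{p:K3}(c). Assume the assertion for some $k<m$. Given $\delta$ and $J$, apply it to $\delta/2$ and to an interval whose closure lies in $J$. Let $s$ be any of the uncountably many points obtained.

Let $H$ be the set of all $x\in L$ for which there are $u\in\Delta$ and $y\in L$ with
\[\pi(x)=(s,0,u),\qquad\pi(y)=(s,\tfrac km,u),\qquad d(x,y)\le\delta/2.\]
Then $H$ is compact, and $\varphi(x):=u$ defines a continuous map of $H$ onto $\Delta$. Take a minimal closed set $H_0\subset H$ with $\varphi[H_0]=\Delta$, and a non-empty relatively open $W\subset H_0$ of $d$-diameter at most $\delta/2$. By minimality, the open set $\Delta\setminus\varphi[H_0\setminus W]$ is non-empty, and it is contained in $\varphi[W]$. So we can find $i_s\in\omega$, large enough that $G_s\subset\G_{m,i_s}$, and $u_s,v_s\in\varphi[W]$ with $u_s(i_s)=0$ and $v_s(i_s)=1$. The triangle inequality for $d$ gives
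\begin{equation}\label{eq:pair}
e\big((s,0,u_s),(s,\tfrac km,v_s)\big)\le\delta.
\end{equation}

Uncountably many of the points $s$ share the same value $i_s=i$. Let $D$ be a countable subset of them which is dense among them in the Euclidean topology. Then $\overline D$ is an uncountable subset of $J$. Let $(w_n)$ be a dense sequence in $\Delta$, and consider the request given by $D_n:=D$ and
\[h_n(\theta,u):=\big(\min\{1,\theta+u(i)/m\},\,w_n\big).\]
The family \eqref{eq:family} is always contained in $\G_{m,i}$. By Proposition~\ref{p:K3}(d), uncountably many $t\in J$ fulfil this request, and they satisfy $G_t\subset\G_{m,i}$.

Let $t$ fulfil the request along $(s_n)$. Then $s_n\to t$ in $S$, and
\[p_t(s_n,0,u_{s_n})=(0,w_n),\qquad p_t(s_n,\tfrac km,v_{s_n})=(\tfrac{k+1}m,w_n).\]
Given $u\in\Delta$, pass to a subsequence along which $w_n\to u$. By Proposition~\ref{p:K3}(a), the points $(s_n,0,u_{s_n})$ and $(s_n,\frac km,v_{s_n})$ then converge to $(t,0,u)$ and $(t,\frac{k+1}m,u)$, respectively. Since $\{e\le\delta\}$ is closed, \eqref{eq:pair} yields the assertion for $k+1$.
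\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $K:=K_3$ and fix $\varepsilon>0$. For $j\ge1$, let $\A_j$ be the set of those $f\in\C(K)$ with $\|f\|_\infty\le j$ for which
\[|f(s,z)-f(s,z')|\le\varepsilon\qquad\text{whenever }s\in S\text{ and }\varrho(z,z')<1/j.\]
By Proposition~\ref{p:K3}(b), $\C(K)=\bigcup_j\A_j$. Let $H\subset K$ contain a point other than $\infty$. The projection of $H\setminus\{\infty\}$ to $S$ has an isolated point $s$, and $H\cap(\{s\}\times Z)$ is relatively open in $H$. Intersecting it with a small ball of the fibre, we get a non-empty relatively open set of $\rho_{\A_j}$-diameter at most $\varepsilon$. Hence $K$ is quasi-Radon--Nikod\'ym.

Next let $\A_0\subset\A_j$ be countable. Compact subsets of $S$ are countable, so outside countably many fibres every $f\in\A_0$ equals $f(\infty)$. Hence $K$ has a countable $\varepsilon$-dense subset $E$ with respect to $\rho_{\A_0}$. Partition $K$ into Borel sets, each within distance $\varepsilon$ of a point of $E$, and move the mass of each set to that point. This shows that every measure in $B_{\C(K)^*}$ is within $\rho_{\A_0}$-distance $\varepsilon$ of the separable set $B_{\ell_1(E)}$. So $\A_j$ is $2\varepsilon$-Asplund, and $\C(K)$ is $\sigma$-Asplund generated.

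Assume now that $K$ is a continuous image of a Radon--Nikod\'ym compact space, and define $e$ as above. Fix $u\in\Delta$. Lemma~\ref{l:growth}, with $k=m=n$ and $\delta=1/n$, provides countable sets $D_n\subset S$, dense in $\R$, such that each $s\in D_n$ satisfies
\[G_s\subset\G_{n,i}\text{ for some }i,\qquad e\big((s,0,u),(s,1,u)\big)\le1/n.\]
By \eqref{eq:equi} and Proposition~\ref{p:K3}(d), some $t$ fulfils the request $(D_n,\Id)_{n\ge1}$, say along $(s_n)$. Then $(s_n,0,u)\to(t,0,u)$ and $(s_n,1,u)\to(t,1,u)$. Hence $e((t,0,u),(t,1,u))=0$, a contradiction.

Finally, suppose that $I$ is an isomorphic embedding of $\C(K)$ into an Asplund generated space $Y$. For large $r$, the operator $I^*$ maps the weak$^*$ compact set $rB_{Y^*}\cap(I^*)^{-1}[K]$ onto $K$. This set is Radon--Nikod\'ym, which contradicts the previous paragraph.
\end{proof}

\section{Open problems and remarks}\label{sec:open}

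The spaces in Theorems~\ref{thm:A} and~\ref{thm:B} are Asplund, since the compacta are scattered. The first of them also has an equivalent strictly convex norm, since $K_1$ is separable. So a descriptive, strictly convex Asplund space need not be LUR renormable. Neither space embeds into a space with a projectional skeleton, because neither has an equivalent LUR norm.

One inclusion in the chain from the Introduction is not decided by our results.

\begin{problem}
Is every weakly \v{C}ech-analytic Banach space descriptive? Is this true at least for spaces which are weak$^*$ Borel in their biduals?
\end{problem}

The compact spaces $K_1$ and $K_3$ have cardinality $\cc$. The much larger cardinal $2^{\beth_\omega}$ is used in the construction of $K_2$ to find locally finite branches by counting.

\begin{question}
Is there, in ZFC, a $\sigma$-fragmentable Banach space of density at most $\cc$ which is not descriptive?
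\end{question}

\begin{thebibliography}{99}

\bibitem{Ar} A.~D.~Arvanitakis, \emph{Some remarks on Radon--Nikod\'ym compact spaces}, Fund. Math. 172 (2002), 41--60.

\bibitem{Av} A.~Avil\'es, \emph{Radon--Nikod\'ym compact spaces of low weight and Banach spaces}, Studia Math. 166 (2005), 71--82.

\bibitem{AG} A.~Avil\'es and D.~Guerrero S\'anchez, \emph{Are Eberlein--Grothendieck scattered spaces $\sigma$-discrete?}, RACSAM 108 (2014), 849--859.

\bibitem{AK} A.~Avil\'es and O.~F.~K.~Kalenda, \emph{Compactness in Banach space theory: selected problems}, RACSAM 104 (2010), 337--352.

\bibitem{AKo} A.~Avil\'es and P.~Koszmider, \emph{A continuous image of a Radon--Nikod\'ym compact space which is not Radon--Nikod\'ym}, Duke Math. J. 162 (2013), 2285--2299.

\bibitem{BKT} M.~R.~Burke, W.~Kubi\'s and S.~Todor\v{c}evi\'c, \emph{Kadec norms on spaces of continuous functions}, Serdica Math. J. 32 (2006), 227--258.

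\bibitem{CCS} C.~Correa, M.~C\'uth and J.~Somaglia, \emph{Characterizations of weakly $\mathcal K$-analytic and Va\v{s}\'ak spaces using projectional skeletons and separable PRI}, arXiv:2110.02320.

\bibitem{vD} E.~K.~van Douwen, \emph{A technique for constructing honest locally compact submetrizable examples}, Topology Appl. 47 (1992), 179--201.

\bibitem{E} G.~A.~Edgar, \emph{Measurability in a Banach space I, II}, Indiana Univ. Math. J. 26 (1977), 663--677, and 28 (1979), 559--579.

\bibitem{F} M.~Fabian, \emph{G\^ateaux differentiability of convex functions and topology: weak Asplund spaces}, Wiley, New York, 1997.

\bibitem{FGMZ} M.~Fabian, G.~Godefroy, V.~Montesinos and V.~Zizler, \emph{Inner characterizations of weakly compactly generated Banach spaces and their relatives}, J. Math. Anal. Appl. 297 (2004), 419--455.

\bibitem{FHM} M.~Fabian, M.~Heisler and E.~Matou\v{s}kov\'a, \emph{Remarks on continuous images of Radon--Nikod\'ym compacta}, Comment. Math. Univ. Carolin. 39 (1998), 59--69.

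\bibitem{FMZ} M.~Fabian, V.~Montesinos and V.~Zizler, \emph{Weak compactness and $\sigma$-Asplund generated Banach spaces}, Studia Math. 181 (2007), 125--152.

\bibitem{FOOR} S.~Ferrari, L.~Oncina, J.~Orihuela and M.~Raja, \emph{Metrization theory and the Kadec property}, Banach J. Math. Anal. 10 (2016), 281--306.

\bibitem{Han} R.~W.~Hansell, \emph{Descriptive sets and the topology of nonseparable Banach spaces}, Serdica Math. J. 27 (2001), 1--66.

\bibitem{H} R.~Haydon, \emph{Trees in renorming theory}, Proc. London Math. Soc. 78 (1999), 541--584.

\bibitem{JNR1} J.~E.~Jayne, I.~Namioka and C.~A.~Rogers, \emph{$\sigma$-fragmentable Banach spaces}, Mathematika 39 (1992), 161--188 and 197--215.

\bibitem{JNR2} J.~E.~Jayne, I.~Namioka and C.~A.~Rogers, \emph{Topological properties of Banach spaces}, Proc. London Math. Soc. 66 (1993), 651--672.

\bibitem{MP} W.~Marciszewski and R.~Pol, \emph{On Banach spaces whose norm-open sets are $F_\sigma$-sets in the weak topology}, J. Math. Anal. Appl. 350 (2009), 708--722.

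\bibitem{MOT} A.~Molt\'o, J.~Orihuela and S.~Troyanski, \emph{Locally uniformly rotund renorming and fragmentability}, Proc. London Math. Soc. 75 (1997), 619--640.

\bibitem{MOTV} A.~Molt\'o, J.~Orihuela, S.~Troyanski and M.~Valdivia, \emph{A nonlinear transfer technique for renorming}, Lecture Notes in Math. 1951, Springer, Berlin, 2009.

\bibitem{N} I.~Namioka, \emph{Radon--Nikod\'ym compact spaces and fragmentability}, Mathematika 34 (1987), 258--281.

\bibitem{NP} I.~Namioka and R.~Pol, \emph{$\sigma$-fragmentability and analyticity}, Mathematika 43 (1996), 172--181.

\bibitem{O} L.~Oncina, \emph{The JNR property and the Borel structure of a Banach space}, Serdica Math. J. 26 (2000), 13--32.

\bibitem{R} M.~Raja, \emph{Kadec norms and Borel sets in a Banach space}, Studia Math. 136 (1999), 1--16.

\end{thebibliography}

\end{document}
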